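# Thick tensor ideals of algebraic supergroups and Lie superalgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the thick tensor ideals in the bounded derived category of finite-dimensional representations of every affine algebraic supergroup, and of every finite-dimensional Lie superalgebra, in characteristic zero. For supergroups we also classify the localizing tensor ideals. The Balmer spectrum is the variety of odd elements whose square lies in the Lie algebra of a fixed maximal torus, modulo conjugation and scaling. Supports are computed by Duflo–Serganova functors. The proof is uniform and uses no classification of Lie superalgebras.

## 1. Introduction

Kac asked for a classification of the finite-dimensional indecomposable modules over classical Lie superalgebras. Su [Su] obtained one for singly atypical $\mathfrak{sl}(m|n)$-modules, including those on which the Cartan subalgebra is not diagonalizable. For $m,n\ge2$ the full problem is wild [Ge].

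As for finite groups [BCR], one then asks when a module $N$ can be built from a module $M$ using cones, shifts, direct summands, and tensor products with arbitrary modules. This is the problem of classifying thick tensor ideals, or equivalently of computing the Balmer spectrum [Bal].

### Previous results

- Boe, Kujawa and Nakano [BKN] solved this problem for the stable category of weight modules over $\mathfrak{gl}(m|n)$, and stated the analogue for $\mathfrak{osp}(2|2n)$. They also treated detecting subalgebras and a parabolic subalgebra of $\mathfrak{gl}(m|n)$. Their main difficulty was constructing modules with prescribed support.
- Hamil–Nakano [HN] and Hamil [Ha] classified localizing tensor ideals for classical Lie superalgebras that have a splitting detecting subalgebra and satisfy a realization hypothesis on supports. These hypotheses hold in type A.
- Serganova–Sherman [SS1] and Serganova–Vaintrob [SV] constructed small splitting subgroups and deduced projectivity criteria. A criterion for general quasireductive supergroups, due to Pevtsova, Serganova and Sherman, is announced in [SSV].

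To my knowledge, the classification was open for general $\mathfrak{osp}(m|2n)$, $\mathfrak q(n)$ and $\mathfrak p(n)$, and for Su's category of all finite-dimensional $\mathfrak{sl}(m|n)$-modules. We solve it in general.

### Main results

Let $k$ be algebraically closed of characteristic zero. Let $G$ be any affine algebraic supergroup over $k$, with even subgroup $G_0$ and Lie superalgebra $\mathfrak g=\mathfrak g_0\oplus\mathfrak g_1$. The group $G_0$ need not be reductive or connected. Write $x^2=\frac12[x,x]$ for $x\in\mathfrak g_1$. Fix a maximal torus $T\subset G_0$ with Lie algebra $\mathfrak t$, and put
$$Y=\{x\in\mathfrak g_1: x^2\in\mathfrak t\}.$$
We include the non-closed points of this variety.

The group $\hat G=G_0\times\mathbb G_m$ acts on $\mathfrak g_1$ by conjugation and scaling. Call two points of $Y$ *equivalent* if they lie in the same $\hat G$-stable closed subsets of $\mathfrak g_1$. Define
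$$\mathfrak X(G)=Y/\!\sim,\quad\text{with the quotient topology.}$$
We identify subsets of $\mathfrak X(G)$ with unions of classes in $Y$. By Lemma 2.2, the closed subsets of $\mathfrak X(G)$ are the closed subsets $Z\subset Y$ that are *saturated*, meaning that $Z(k)=Y(k)\cap \hat G(k)Z(k)$.

Let $\mathcal T$ be the homotopy category of complexes of injective $G$-modules. Its compact objects form $D^b(\operatorname{rep}G)$, where $\operatorname{rep}$ denotes finite-dimensional modules. For $M\in\mathcal T$, put
$$\operatorname{supp}M=\{x\in Y: DS_xM\neq0\}.$$
Here $DS_x$ is the Duflo–Serganova functor [DS, GHSS]. For a module, it is the cohomology of $x$ on $\ker x^2$. Complexes are treated in §2.2.

**Theorem A.** *Let $G$ be any affine algebraic supergroup over $k$.*

1. *Support gives a bijection between the localizing tensor ideals of $\mathcal T$ and the subsets of $\mathfrak X(G)$.*
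2. *The supports of objects of $D^b(\operatorname{rep}G)$ are exactly the closed subsets of $\mathfrak X(G)$. Every nonempty closed subset is the support of a finite-dimensional module.*
3. *Support gives a bijection between the thick tensor ideals of $D^b(\operatorname{rep}G)$ and the specialization-closed subsets of $\mathfrak X(G)$. Moreover, $\operatorname{Spc}D^b(\operatorname{rep}G)\cong\mathfrak X(G)$.*

In particular, for finite-dimensional $M$ and $N$, the module $N$ can be built from $M$ if and only if $DS_xM=0$ implies $DS_xN=0$ for all $x\in Y(k)$.

Now let $\mathfrak g$ be any finite-dimensional Lie superalgebra. Let $\mathfrak h$ be a Cartan subalgebra of a maximal semisimple subalgebra of $\mathfrak g_0$. Let $G_{\rm ad}\subset GL(\mathfrak g_1)$ be the smallest algebraic group whose Lie algebra contains $\operatorname{ad}\mathfrak g_0$. Define $\mathfrak X(\mathfrak g)$ as above, using $Y(\mathfrak g)=\{x\in\mathfrak g_1:x^2\in\mathfrak h\}$ and $G_{\rm ad}\times\mathbb G_m$.

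**Theorem B.** *Parts 2 and 3 of Theorem A hold for the category $\operatorname{rep}\mathfrak g$ of all finite-dimensional $\mathfrak g$-modules, with $\mathfrak X(\mathfrak g)$ in place of $\mathfrak X(G)$.*

Section 7 applies these theorems to stable categories, to the basic classical Lie superalgebras, and to symmetric tensor categories of moderate growth.

### Method

We construct a residue object for each point of $Y$ and show that these objects generate $\mathcal T$. This follows the pattern of [N1, BIKP], combined with a form of BGG duality.

To determine the topology, we use the de Rham complex of $G/T$. Its Euler characteristic is nonzero, as in the splitting principle, and it can be localized along closed subsets of $Y$. The vanishing argument in §5 adapts a trick of Schwarz and Zaboronsky [SZ]; see also [SS2]. The idea that a faithful functor controls the topology of the spectrum appears in [Sa].

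## 2. Preliminaries

### 2.1. Complexes

Modules are rational supermodules, and morphisms are even. We change the parity of the odd-degree terms of every complex. A complex is then a $\mathbb Z$-graded $G$-module with an odd differential $d$ of degree one, which commutes with $G_0$ and supercommutes with $\mathfrak g$. Signs are governed by parity alone. The suspension $\Sigma$ shifts both degree and parity.

The category $\mathcal T$ is compactly generated, with compact objects $D^b(\operatorname{rep}G)$ [Kr, §2]. An injective module tensored with any module is injective. As in [BK], $\mathcal T$ is therefore a tensor triangulated category. Its unit is an injective resolution $I$ of $k$, and its compact objects are rigid.

We regard an arbitrary complex $M$ as the object $M\otimes I$ of $\mathcal T$. This has the following standard properties.

- It preserves sums and tensor products, sends short exact sequences to triangles, and kills contractible complexes.
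- It inverts quasi-isomorphisms of bounded-below complexes. In particular, a bounded-below complex with finite-dimensional total cohomology is compact.
- A directed union of complexes $M_\alpha$ lies in the localizing subcategory generated by the $M_\alpha$. Indeed, it is their homotopy colimit, as one checks by mapping into it from finite-dimensional complexes.

### 2.2. Duflo–Serganova functors

For a field $K\supset k$, let $K_u=K[u^{\pm1}]$, with $u$ even of degree one. Let $x\in Y(K)$ and let $M$ be a complex. On $M\otimes K_u$, the operator $x^2$ is diagonalizable, and
$$\partial_x=d+ux\quad\text{satisfies}\quad \partial_x^2=u^2x^2.$$
Define $DS_xM$ to be the cohomology of $\partial_x$ on $\ker x^2$. For a point of the scheme $Y$, take $K$ to be its residue field.

**Lemma 2.1.** *The functor $DS_x$ preserves sums and homotopies, and sends short exact sequences to long exact sequences. Moreover,*
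$$DS_x(M\otimes N)\cong DS_xM\otimes_{K_u}DS_xN,\qquad DS_x(M\otimes I)\cong DS_xM.$$
*The vanishing of $DS_xM$ is unaffected by extending $K$, or by replacing $x$ with a $\hat G(K)$-conjugate in $Y(K)$.*

*Proof.* The first sentence holds because taking $\ker x^2$ is exact.

Write $M_c$ for the $c$-eigenspace of $x^2$ on $M\otimes K_u$. The complex computing $DS_x(M\otimes N)$ is $\bigoplus_c M_c\otimes_{K_u}N_{-c}$. For $c\ne0$, the operator $(2u^2c)^{-1}\partial_x\otimes1$ contracts the corresponding summand. For $c=0$, apply the Künneth formula over the graded field $K_u$.

Next, $DS_x$ kills bounded-below acyclic complexes $M$. The component of highest $M$-degree in a cycle is a $d$-boundary, so subtracting a $\partial_x$-boundary lowers that degree, and this process terminates. Hence $DS_xI=K_u$, which gives the second isomorphism.

Invariance under field extension and conjugation is immediate. Scaling $x$ amounts to rescaling $u$. ∎

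Thus support is defined on $\mathcal T$, and
$$\operatorname{supp}(M\otimes N)=\operatorname{supp}M\cap\operatorname{supp}N.$$

### 2.3. Generic orbits

Call a nonempty $\hat G$-stable closed subset $W\subset\mathfrak g_1$ *$\hat G$-irreducible* if $\hat G$ permutes its irreducible components transitively. By Rosenlicht's theorem [Ro], some dense stable open subset $U\subset W$ has a geometric quotient $U\to U/\hat G$. If $W$ is reducible, remove the intersections of its components, apply the theorem to one component and its stabilizer, and translate.

Let $X_W$ be the generic fibre of this quotient. It is a reduced variety over $K_0=k(W)^{\hat G}$, and it becomes a single orbit over every algebraically closed extension of $K_0$.

**Lemma 2.2.** *Two points of $Y$ are equivalent if and only if, for some field $K$, they underlie $\hat G(K)$-conjugate elements of $Y(K)$. A closed subset of $Y$ is a union of classes if and only if it is saturated.*

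*Proof.* Conjugate points are clearly equivalent. Conversely, let $W$ be the smallest stable closed set containing two equivalent points. It is $\hat G$-irreducible. By minimality, both points lie in $U$ and map to the generic point of $U/\hat G$. They therefore lie in $X_W$, and become conjugate over a common algebraically closed extension of their residue fields over $K_0$.

It follows that a closed set $Z$ is a union of classes exactly when $Y\cap\hat GZ=Z$. Both sides are constructible, so this equality can be tested on $k$-points. ∎

By Lemmas 2.1 and 2.2, every support is a subset of $\mathfrak X(G)$.

### 2.4. The coordinate ring

Put $\mathcal O=k[G]$, with left and right regular actions $L$ and $R$. Unless stated otherwise, $G$ acts through $L$, and invariants are taken for $R$. We use two standard facts; see [Ma].

First, with $n=\dim\mathfrak g_1$,
$$G\cong\mathbb A^{0|n}\times G_0\quad\text{as right }G_0\text{-superschemes}.\tag{2.1}$$

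Second, let $J\subset\mathcal O$ be the nilpotent ideal generated by the odd elements. Left translation gives $\operatorname{gr}_J\mathcal O=k[G_0]\otimes\Lambda\mathfrak g_1^*$. For $x\in\mathfrak g_1$, the derivations $R_x$ and $L_x$ map $J^j$ to $J^{j-1}$. At $g\in G_0$, their symbols are the contractions
$$\operatorname{gr}R_x=\iota_x,\qquad \operatorname{gr}L_x=-\iota_{\operatorname{Ad}(g^{-1})x}.\tag{2.2}$$

## 3. The Koszul functor and residue objects

Let $S=k[\mathfrak g_1]$, regarded as purely even, with linear functions in degree one. Let $\mathcal A$ be the category of graded $G_0$-equivariant $S$-modules. Equivalently, its objects are the $\hat G$-equivariant quasi-coherent sheaves on $\mathfrak g_1$.

Choose bases $x_i$ of $\mathfrak g_1$ and $e_a$ of $\mathfrak g_0$. Let $\xi_i\in S$ be the coordinates dual to the $x_i$, and write $x^2=\sum_a q_a(x)e_a$. For $N\in\mathcal A$, define
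$$q_N:N\to N,\qquad v\mapsto\sum_a q_a\,(e_av).$$
This natural operator is $G_0$-equivariant and has degree two. Since $[x^2,x]=0$, we have $q_S=0$, and hence $q_N$ is $S$-linear. On the fibre of $N$ at $x$, it induces the isotropy action of $x^2$.

Let $\mathcal A_0\subset\mathcal A$ consist of the $N$ with $q_N=0$. It contains $S$ and is closed under subquotients and sums.

For $N\in\mathcal A$, put
$$\Phi N=(\mathcal O\otimes N)^{G_0},\qquad \delta=\sum_iR_{x_i}\otimes\xi_i.$$
By (2.1), $\Phi$ is exact and preserves colimits. On invariants we have $R_{e_a}\otimes1=-1\otimes e_a$, so
$$\delta^2=\sum_aR_{e_a}\otimes q_a=-\Phi(q_N).\tag{3.1}$$
Thus $\Phi N$ is a complex of $G$-modules whenever $N\in\mathcal A_0$.

**Lemma 3.1.** *The object $\Phi S$ is the unit of $\mathcal T$. For every $\hat G$-stable closed $W\subset\mathfrak g_1$, the object $C_W=\Phi(k[W])$ is compact and has support $Y\cap W$.*

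*Proof.* Filter $C_W$ by the powers of $J$. This is a finite filtration, which $\delta$ lowers by at most one step. Evaluation at $1\in G_0$ identifies the associated graded with $\Lambda\mathfrak g_1^*\otimes k[W]$. By (2.2), the symbol of $\delta$ is the Koszul differential of the sequence $(\xi_i)$.

The associated graded of the cohomology of $C_W$ is therefore a subquotient of $\operatorname{Tor}^S(k,k[W])$, which is finite-dimensional. As $C_W$ is bounded below, it is compact. For $W=\mathfrak g_1$, this Tor is one-dimensional, and $1\otimes1$ is a nonzero cocycle of lowest degree. Hence $k\to\Phi S$ is a quasi-isomorphism.

Let $y\in Y(K)$. The symbol of $\partial_y=\delta+uL_y$ is the Koszul differential of the sequence $(\xi_i-u\xi_i(y))$ on $k[W]\otimes K_u$. If $y\notin W$, this sequence generates the unit ideal, because $W$ is a cone. The associated graded is then acyclic, as is its direct summand $\ker y^2$. Hence $DS_yC_W=0$.

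If $y\in W$, evaluate at the identity of $G$ and at the point $uy$ of $W$. By (2.2), this gives a map to $K_u$ that kills all $\partial_y$-boundaries. It sends the cycle $1$ to $1$, so $DS_yC_W\ne0$. ∎

**Lemma 3.2.** *For every $P\in\mathcal A$, the complexes $\Phi(\ker q_P)$ and $\Phi(\operatorname{coker}q_P)$ are isomorphic in $\mathcal T$.*

*Proof.* Put $B=\Phi P$. By (3.1), the two complexes are $\ker\delta^2$ and $\operatorname{coker}\delta^2$. Give $E=B\oplus\Sigma B$ the differential
$$(a,b)\mapsto(\delta a+b,\,-\delta^2a-\delta b).$$
The homotopy $(a,b)\mapsto(0,a)$ contracts $E$.

Consider the subcomplexes $E_1=\ker\delta^2\oplus0$ and $E_2=B\oplus\Sigma\delta^2B$. The quotient $E_2/E_1$ is contracted by $(a,\delta^2c)\mapsto(-c,0)$. Also $E/E_2=\Sigma\operatorname{coker}\delta^2$. Thus, in $\mathcal T$,
$$\ker\delta^2=E_1\cong E_2\cong\Sigma^{-1}(E/E_2)=\operatorname{coker}\delta^2.\qquad∎$$

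For any $x\in\mathfrak g_1\otimes K$, define a complex of $G$-modules over $k$ by
$$\kappa(x)=\bigl(\ker(R_{x^2}:\mathcal O\otimes K_u\to\mathcal O\otimes K_u),\ uR_x\bigr).$$
Multiplication by $u$ identifies $\kappa(x)$ with its degree shift, so its parity shift is $\Sigma\kappa(x)$. Extending $K$ replaces $\kappa(x)$ by a sum of copies of itself.

**Lemma 3.3.** *For $x\in Y(K)$ and every complex $M$, there is a homotopy equivalence*
$$\kappa(x)\otimes M\simeq\kappa(x)\otimes_{K_u}DS_xM.$$
*In particular, $\kappa(x)\otimes M$ is a sum of shifts of $\kappa(x)$. The support of $\kappa(x)$ is the class of $x$.*

*Proof.* Regard elements of $\mathcal O\otimes M$ as maps $\varphi:G\to M$. The tensor identity $\varphi\mapsto(g\mapsto g^{-1}\varphi(g))$ carries the diagonal left action to $L\otimes1$, and carries $R\otimes1$ to the diagonal right action. It gives
$$\kappa(x)\otimes M\cong\bigoplus_c\mathcal O_{-c}\otimes_{K_u}M_c,$$
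where $\mathcal O_{-c}$ is the $(-c)$-eigenspace of $R_{x^2}$ on $\mathcal O\otimes K_u$. Here $G$ acts only on the first factor, and the differential is $uR_x\otimes1+1\otimes\partial_x$.

For $c\ne0$, the $G$-linear homotopy $(2u^2c)^{-1}1\otimes\partial_x$ contracts the summand. For $c=0$, the complex $(M_0,\partial_x)$ is homotopy equivalent over $K_u$ to its cohomology. This proves the formula.

Evaluation at the identity, followed by multiplication $K_u\otimes K_u\to K_u$, shows that $DS_x\kappa(x)\ne0$, as in Lemma 3.1.

Suppose that $DS_y\kappa(x)\ne0$. Applying $DS_y$ to the formula shows that $DS_yM=0$ if and only if $DS_xM=0$. Taking $M=C_W$ shows that $x$ and $y$ lie in the same stable closed sets $W$. ∎

## 4. The residue objects generate

Let $\mathcal L$ be the localizing subcategory generated by the $\kappa(x)$ for $x\in Y$. It is a tensor ideal by Lemma 3.3.

**Theorem 4.1.** $\mathcal L=\mathcal T$.

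*Proof.* Put $\mathcal S=\{N\in\mathcal A_0:\Phi N\in\mathcal L\}$. This class is closed under sums, summands and directed unions. It has the two-out-of-three property for short exact sequences with all terms in $\mathcal A_0$. Since $\Phi S$ is the unit, it suffices to prove $\mathcal S=\mathcal A_0$.

We use noetherian induction on stable closed sets $W$ to show that every $N\in\mathcal A_0$ supported on $W$ belongs to $\mathcal S$. The empty case is trivial.

**Step 1: reduction.** Every $N$ is a directed union of finitely generated equivariant submodules. Each of these is killed by a product of ideals of $\hat G$-irreducible components of $W$. After filtering, we may assume that $W$ is $\hat G$-irreducible and that $N$ is a $k[W]$-module.

Call a $k[W]$-module *torsion* if it vanishes at the generic points of $W$. By induction, every torsion module in $\mathcal A_0$ belongs to $\mathcal S$.

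**Step 2: the generic orbit.** Use the notation of §2.3. Let $K=\overline{K_0}$, and consider
$$(X_W)_K\xrightarrow{\ \pi\ }X_W\xrightarrow{\ i\ }W.$$
Choose $x\in X_W(K)$, with stabilizer $H\subset\hat G_K$. If $x^2$ is semisimple, conjugate $x$ so that $x\in Y(K)$.

Equivariant quasi-coherent sheaves on $(X_W)_K=\hat G_K/H$ are the same as representations of $H$ over $K$. Let $\Psi=i_*\pi_*$, viewed as a functor on these representations. It has three properties.

(a) It is left exact, preserves sums, and sends surjections to maps with torsion cokernel.

(b) The operator $q_{\Psi V}$ is induced by the action of $x^2\in\operatorname{Lie}H$ on $V$.

(c) If $V$ is the fibre of $N$ at $x$, then $N$ maps to a direct summand of $\Psi V$ with torsion kernel and cokernel.

To verify these, note that $i$ is a flat quasi-compact monomorphism. Hence $i^*i_*=\mathrm{id}$. Also, modules killed by $i^*$ are torsion. Since $\pi$ is affine, $i^*\Psi=\pi_*$ is exact, which gives (a). Property (b) follows from the description of $q$ on fibres. For (c), use $N\to i_*i^*N$ and the identity $\Psi V=K\otimes_{K_0}i_*i^*N$.

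Let $C\subset H$ be the smallest closed subgroup whose Lie algebra contains $x^2$. It is normal, because $H$ preserves $Kx^2$. The representations killed by $x^2$ are exactly those of $H/C$, and $\Psi$ sends them into $\mathcal A_0$.

**Step 3: the module $\Psi(K[H/C])$ belongs to $\mathcal S$.** Put
$$P=\Psi(K[H])=K[\hat G]=k[G_0]\otimes K_u.$$
The ring $S$ acts through the orbit map $(g,u)\mapsto u\operatorname{Ad}(g)x$. By (a) and (b), $\Psi(K[H/C])=\ker q_P$.

Evaluation at $1\in G_0$ identifies $\Phi P$ with $\mathcal O\otimes K_u$, and identifies $\delta$ with $uR_x$. Therefore
$$\Phi(\ker q_P)=\kappa(x).$$
If $x^2$ is semisimple, this object belongs to $\mathcal L$.

Otherwise, write the Jordan decomposition as $x^2=s+e$, with $e\ne0$ nilpotent. The subgroup $\mathbb G_a=\exp(Ke)$ is normal in $H$. The torsor $H\to H/\mathbb G_a$ has affine base and is therefore trivial. Thus $e$ acts surjectively and locally nilpotently on $K[H]$.

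It follows that $s+e$ is surjective on $K[H]$. It is invertible on each eigenspace of $s$ with nonzero eigenvalue, and it equals $e$ on $\ker s$. By (a), $\operatorname{coker}q_P$ is torsion. This cokernel lies in $\mathcal A_0$, and hence in $\mathcal S$. Lemma 3.2 now gives $\ker q_P\in\mathcal S$.

**Step 4: conclusion.** Representations of an affine algebraic group in characteristic zero have injective dimension at most the dimension of its unipotent radical. Every representation $V$ of $H/C$ therefore has a finite resolution by summands of sums of $K[H/C]$. Property (a) and Step 3 give $\Psi V\in\mathcal S$.

Since $q_N=0$, this applies to the fibre of $N$ at $x$. Property (c) gives $N\in\mathcal S$. ∎

**Proof of Theorem A(1).** By Theorem 4.1, every $M\in\mathcal T$ lies in the localizing subcategory generated by the objects $\kappa(x)\otimes M$. Lemma 3.3 then gives
$$\operatorname{Loc}^{\otimes}(M)=\operatorname{Loc}\bigl(\kappa(x):x\in\operatorname{supp}M\bigr).\tag{4.1}$$
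Thus a localizing tensor ideal is determined by its support.

Conversely, for any $V\subset\mathfrak X(G)$, the subcategory
$$\mathcal T_V=\{M:\operatorname{supp}M\subset V\}$$
is a localizing tensor ideal. Its support is $V$ by Lemma 3.3. ∎

In particular, an object with empty support is zero.

## 5. Supports of compact objects

### 5.1. Closedness

**Lemma 5.1.** *The support of a compact object is closed in $Y$.*

*Proof.* Represent the object by a finite-dimensional complex $M$. To test the vanishing of $DS_xM$, we may set $u=1$.

Let $Y'\subset Y$ be irreducible and closed, with generic point $\eta$. Write $M=M'\oplus M''$, where $M'$ is the sum of the $T$-weight spaces $M_\lambda$ such that $\lambda(x^2)$ vanishes identically on $Y'$, and $M''$ is the sum of the others. At $\eta$, these summands are the kernel and image of $\eta^2$. They are therefore stable under $d+\eta$, and hence under $d+x$ for all $x\in Y'$.

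The cohomology of $(M',d+x)$ is thus a summand of $DS_xM$ throughout $Y'$. It equals $DS_xM$ on the dense open set where $x^2$ is invertible on $M''$. By semicontinuity of rank, if $\eta\in\operatorname{supp}M$ then $Y'\subset\operatorname{supp}M$. If $\eta\notin\operatorname{supp}M$, the support misses a dense open subset of $Y'$.

Apply this dichotomy to each irreducible component of the closure of $\operatorname{supp}M$. ∎

### 5.2. The de Rham complex of $G/T$

The objects $C_W$ realize only those closed sets that come from stable closed subsets of $\mathfrak g_1$. In general there are more, as Example 7.4 shows. The following proposition is the key to realizing them all.

**Proposition 5.2.** *Let $Z\subset Y$ be closed and saturated. If $\operatorname{supp}M\subset Z$ and $\operatorname{supp}N\cap Z=\varnothing$, then $\operatorname{Hom}_{\mathcal T}(M,N)=0$.*

*Proof.* **Step 1: a compact object of nonzero dimension.** Left-invariant forms identify the de Rham algebra of $G$ with the Chevalley–Eilenberg algebra
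$$\Omega=\mathcal O\otimes\Lambda\mathfrak g_0^*\otimes S.$$
Here $\mathfrak g_0^*$ is odd of degree one. Put
$$\widetilde A=\mathcal O\otimes\Lambda(\mathfrak g_0/\mathfrak t)^*\otimes S,\qquad A=\widetilde A^{\,T}.$$
Then $A$ is the subcomplex of $T$-basic forms, that is, the de Rham complex of $G/T$.

By (2.1), $G/T\cong\mathbb A^{0|n}\times G_0/T$. The de Rham cohomology of $\mathbb A^{0|n}$ is $k$. Each component of $G_0/T$ is an affine-space bundle over a flag variety. Hence the cohomology of $A$ is finite-dimensional, nonzero and purely even.

Thus $A$ is compact with nonzero categorical dimension, and the unit is a retract of $A^*\otimes A$. Consequently,
$$A\otimes\varphi=0\ \Longrightarrow\ \varphi=0\quad\text{for every morphism }\varphi\text{ of }\mathcal T.\tag{5.1}$$

**Step 2: localization along $Z$.** The set $Z$ is a $T$-stable cone. It is cut out in $\mathfrak g_1$ by homogeneous $T$-eigenvectors $f_1,\dots,f_r\in S$.

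If $f$ is a product of some of the $f_i$, the derivation $d$ extends to $\Omega[f^{-1}]$. Its $T$-basic forms make up a complex of $G$-modules $A_f=(\widetilde A[f^{-1}])^T$. Consider the finite Čech complex
$$A\longrightarrow\bigoplus_iA_{f_i}\longrightarrow\bigoplus_{i<j}A_{f_if_j}\longrightarrow\cdots.$$
Its cohomology objects for the Čech differential are the equivariant dg $A$-modules
$$A^{(j)}=\bigl(\mathcal O\otimes\Lambda(\mathfrak g_0/\mathfrak t)^*\otimes H^j_Z(S)\bigr)^T.$$
Let $E$ be its total complex. We obtain a triangle
$$E\longrightarrow A\longrightarrow F\longrightarrow\Sigma E.\tag{5.2}$$
Here $E$ is a finite iterated extension of shifts of the $A^{(j)}$. The object $F$ is a finite iterated extension of shifts of the $A_f$, with $f$ a nonempty product.

**Step 3: supports.** We claim that $\operatorname{supp}E\subset Z$ and $\operatorname{supp}F\cap Z=\varnothing$.

A $T$-stable complement to $\mathfrak t$ in $\mathfrak g_0$ gives an algebra retraction $\Omega\to\widetilde A$. Composing it with $d$ gives a $T$-equivariant odd derivation $\tilde d$ of $\widetilde A$, which agrees with $d$ on $A$. The same holds after inverting $f$.

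Fix $y\in Y(K)$, with $K$ algebraically closed. On $B=\widetilde A\otimes K_u$, consider the odd derivation $D=\tilde d+uL_y$. Let $\mathfrak n\subset B$ be the nilpotent ideal generated by the odd elements. Then
$$B/\mathfrak n=K[G_0\times\mathfrak g_1\times\mathbb G_m].$$
By the Leibniz rule, the classes of $Da$, for $a$ odd, form an ideal $\mathfrak a\subset B/\mathfrak n$.

Let $(g,z,u)$ be a zero of $\mathfrak a$. Taking $a\in\mathcal O$ odd and using (2.2) gives
$$z=u\operatorname{Ad}(g^{-1})y.$$
For $\theta\in(\mathfrak g_0/\mathfrak t)^*$, the Chevalley–Eilenberg formula shows that $D\theta$ has value $\pm\theta(z^2)$. Hence $z^2\in\mathfrak t$. Thus $z$ belongs to $Y(K)$ and is conjugate to $y$. Saturation gives
$$z\in Z\iff y\in Z.$$

We now apply the Nullstellensatz.

- If $y\in Z$, each nonempty product $f$ of the $f_i$ has a power in $\mathfrak a$. Hence there is an odd $a\in B[f^{-1}]$ with $Da\in1+\mathfrak n[f^{-1}]$.
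- If $y\notin Z$, then $\mathfrak a+(f_1,\dots,f_r)$ is the unit ideal. Hence there is an odd $a\in B$ with $Da\in1+\mathfrak n+(f_1,\dots,f_r)$.

The algebras and the ideals in these last two congruences are graded by degree, by $T$-weight, and by the eigenvalue of $L_{y^2}$. The operator $D$ has tridegree $(1,0,0)$. We may therefore replace $a$ by its component of tridegree $(-1,0,0)$.

Multiplication by $a$ now acts on the complex computing $DS_yA_f$ in the first case, and on the complex computing $DS_yA^{(j)}$ in the second. It is a null-homotopy for multiplication by $Da$. But $Da-1$ acts locally nilpotently, since $\mathfrak n$ is nilpotent and each element of $H_Z^j(S)$ is killed by a power of $(f_1,\dots,f_r)$. So multiplication by $Da$ is both bijective and null-homotopic, and the complex is acyclic. This proves the claim.

**Step 4: conclusion.** The objects $F\otimes M$ and $E\otimes N$ have empty support, so they vanish. By (5.2), $E\otimes M\to A\otimes M$ is an isomorphism. For any $\varphi:M\to N$, the map $A\otimes\varphi$ therefore factors through $E\otimes N=0$. By (5.1), $\varphi=0$. ∎

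### 5.3. Realization

We use the localization theorem of Neeman and Thomason [N2]. Suppose that $V$ is a union of supports of compact objects. By (4.1), $\mathcal T_V$ is generated by compact objects. There are therefore functorial triangles
$$\Gamma_VM\to M\to Q_VM\to\Sigma\Gamma_VM,$$
with $\Gamma_VM\in\mathcal T_V$ and $Q_VM\in\mathcal T_V^\perp\simeq\mathcal T/\mathcal T_V$. The functor $Q_V$ sends compact objects of $\mathcal T$ to compact objects of $\mathcal T_V^\perp$. If $P$ is compact in $\mathcal T_V^\perp$, then $P\oplus\Sigma P\cong Q_VC$ for some compact $C\in\mathcal T$.

By rigidity, $Q_VM$ tensored with any compact object of $\mathcal T_V$ is zero. Hence
$$\operatorname{supp}\Gamma_VM=V\cap\operatorname{supp}M,\qquad \operatorname{supp}Q_VM=\operatorname{supp}M\setminus V.\tag{5.3}$$

**Proposition 5.3.** *Every closed saturated $Z\subset Y$ is the support of a compact object.*

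*Proof.* We prove this for $Z\cap W$, by noetherian induction on the stable closed set $W\subset\mathfrak g_1$. Taking direct sums reduces us to the case where $W$ is $\hat G$-irreducible.

The set $\hat GZ\cap W$ is stable and constructible, so it contains either none or all of the generic points of $W$. If it contains none, replace $W$ by the smaller set $\overline{\hat GZ\cap W}$ and apply induction.

Otherwise, $W'=\overline{W\setminus\hat GZ}$ is a proper stable closed subset of $W$. By saturation,
$$U:=(Y\cap W)\setminus W'\subset Z.$$
By induction, $V=Z\cap W'$ is the support of a compact object $C'$. Also $V'=Y\cap W'$ is the support of $C_{W'}$.

Put $P=Q_VC_W$, and consider the triangle
$$\Gamma_{V'}P\to P\to Q_{V'}P\to\Sigma\Gamma_{V'}P.$$
By (5.3), the third term has support $U\subset Z$. The first has support $V'\setminus V$, which is disjoint from $Z$. By Proposition 5.2, the last map is zero.

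Thus $P'=Q_{V'}P$ is a summand of $P$, and so is compact in $\mathcal T_V^\perp$. Choose a compact $C''\in\mathcal T$ with $Q_VC''\cong P'\oplus\Sigma P'$. Then $\operatorname{supp}C''\setminus V=U$, and
$$\operatorname{supp}(C'\oplus C'')=V\cup U=Z\cap W.\qquad∎$$

**Proof of Theorem A(2).** Lemma 5.1 and Proposition 5.3 give the first assertion.

For the second, the finite-dimensional module $P_0=C_{\{0\}}=k[G/G_0]$ contains $k$ and has support $\{0\}$. Consider a finite-dimensional complex $M^a\to\cdots\to M^b$ with $a<b$. Pushing out along $M^a\hookrightarrow P_0\otimes M^a$ gives a quasi-isomorphic complex whose first term is supported in $\{0\}$. Deleting that term does not change the support away from $0$.

Repeat until a single module remains, and then add $P_0$. Since every nonempty closed cone contains $0$, this module has the required support. ∎

**Proof of Theorem A(3).** Let $M,N$ be compact, with $\operatorname{supp}N\subset\operatorname{supp}M$. By (4.1), $N$ lies in the localizing tensor ideal generated by $M$. Since $N$ is compact, it lies in the thick tensor ideal generated by $M$ [N2].

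A closed subset of $Y$ has finitely many generic points. If it is contained in a union of closed supports, it is therefore contained in a finite subunion. Taking finite direct sums shows that every thick tensor ideal is determined by its support. By part 2, the possible supports are exactly the unions of closed subsets of $\mathfrak X(G)$.

The space $\mathfrak X(G)$ is noetherian, and it is $T_0$ because the closed sets $Y\cap W$ separate classes. Any closed subset is the union of the closures of the classes of its finitely many generic points in $Y$. Hence every irreducible closed subset has a unique generic point.

Thus $(\mathfrak X(G),\operatorname{supp})$ is a classifying support datum. By [Bal, Theorem 5.2], the map $x\mapsto\{M:DS_xM=0\}$ is a homeomorphism onto the Balmer spectrum. ∎

## 6. Proof of Theorem B

Write a Levi decomposition $\mathfrak g_0=\mathfrak s\ltimes\mathfrak r$, with $\mathfrak h\subset\mathfrak s$. The algebra $\mathfrak h$ is diagonalizable on every finite-dimensional module. So for $x\in Y(\mathfrak g)$, the functor $DS_x$ is defined on $D^b(\operatorname{rep}\mathfrak g)$, and has the exactness and tensor properties of Lemma 2.1.

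Let $N_0=k\oplus\mathfrak g_0/[\mathfrak g_0,\mathfrak g_0]$, where $a\in\mathfrak g_0$ sends $1$ to $\bar a$ and kills the second summand. Call a finite-dimensional $\mathfrak g$-module $V$ *large* if it is faithful and contains $U(\mathfrak g)\otimes_{U(\mathfrak g_0)}N_0$ as a summand. By Ado's theorem, any finite collection of finite-dimensional modules occurs among the summands of a large module.

For large $V$, let $G_{V,0}\subset GL(V)_0$ be the smallest algebraic subgroup whose Lie algebra contains $\mathfrak g_0$. It normalizes $\mathfrak g_1$. The Harish-Chandra pair
$$(G_{V,0},\ \operatorname{Lie}G_{V,0}\oplus\mathfrak g_1)$$
defines an algebraic supergroup $G_V$. Every summand of $V$ is a $G_V$-module, and the image of $G_{V,0}$ in $GL(\mathfrak g_1)$ is $G_{\rm ad}$.

Choose a maximal torus of $G_{V,0}$ with Lie algebra $\mathfrak t\supset\mathfrak h$. We claim that
$$\mathfrak t\cap\mathfrak g_0=\mathfrak h.$$
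An element $a$ of this intersection acts both semisimply and nilpotently on $N_0\subset V$. Hence $a\in[\mathfrak g_0,\mathfrak g_0]=\mathfrak s\oplus[\mathfrak g_0,\mathfrak r]$. Its $\mathfrak s$-component centralizes $\mathfrak h$, and so lies in $\mathfrak h$. The remaining component lies in $\mathfrak t\cap[\mathfrak g_0,\mathfrak r]$. This intersection is zero, because $[\mathfrak g_0,\mathfrak r]$ acts nilpotently on the faithful module $V$. The claim follows.

Consequently, $\mathfrak X(G_V)=\mathfrak X(\mathfrak g)$ for every large $V$. Restriction
$$D^b(\operatorname{rep}G_V)\to D^b(\operatorname{rep}\mathfrak g)$$
is an exact tensor functor that preserves supports. Any two bounded complexes of finite-dimensional $\mathfrak g$-modules come from a single $G_V$. To see this, take $V$ containing the sum of all their terms as a summand; the $\mathfrak g$-linear differentials then commute with $G_{V,0}$.

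Theorem A(2) for the groups $G_V$ now gives part 2 for $\mathfrak g$. Theorem A(3) shows that $\operatorname{supp}N\subset\operatorname{supp}M$ forces $N$ into the thick tensor ideal generated by $M$. The rest of the proof of A(3) applies unchanged. ∎

## 7. Consequences and examples

Recall that $G$ is *quasireductive* if the identity component of $G_0$ is reductive. Its projective and injective modules then coincide.

**Corollary 7.1.** *Let $G$ be quasireductive. The stable category of finite-dimensional $G$-modules has Balmer spectrum $\mathfrak X(G)\setminus\{0\}$. The localizing tensor ideals of the stable category of all $G$-modules correspond to the subsets of this space. A module of any dimension is projective if and only if its support is contained in $\{0\}$.*

*Proof.* The object $\kappa(0)$ is a sum of degree shifts of $\mathcal O$. Hence $\mathcal T_{\{0\}}$ is generated by the injective modules. As in [Kr, BK], the large stable category is $\mathcal T/\mathcal T_{\{0\}}$. The small one is the quotient of $D^b(\operatorname{rep}G)$ by the compact objects of $\mathcal T_{\{0\}}$. Now apply Theorem A. ∎

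**Corollary 7.2.** *Let $\mathcal C$ be a finitely tensor-generated symmetric tensor category of moderate growth over $k$. Write $\mathcal C=\operatorname{rep}(G,z)$, with $G$ an algebraic supergroup, by Deligne's theorem [De]. Then $\operatorname{Spc}D^b(\mathcal C)\cong\mathfrak X(G)$.*

*Proof.* The category $\mathcal C$ consists of the modules on which $z$ acts as the parity operator. Thus $\operatorname{rep}G=\mathcal C\oplus\Pi\mathcal C$, where $\Pi$ changes parity. The assignment $\mathcal I\mapsto\mathcal I\oplus\Pi\mathcal I$ identifies the thick tensor ideals and the spectra of the two derived categories. ∎

For the basic classical algebras there is a smaller model. Let $k=\mathbb C$, and let $G$ be connected and quasireductive, with Lie superalgebra $\mathfrak{gl}(m|n)$, $\mathfrak{osp}(m|2n)$, $D(2,1;\alpha)$, $G(3)$ or $F(4)$. Let $D$ be the defect subgroup of [SS1, SV]. Its even subgroup is a torus, and its odd Lie algebra is
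$$\mathfrak f_1=\bigoplus_{i=1}^d(\mathfrak g_{\alpha_i}\oplus\mathfrak g_{-\alpha_i}).$$
Here $d$ is the defect, and the $\alpha_i$ are linearly independent, mutually orthogonal isotropic roots.

**Corollary 7.3.** *For these $G$, the closed subsets of $\mathfrak X(G)$ correspond to the closed cones in $\mathfrak f_1$ that are unions of sets $\mathfrak f_1\cap G_0x$.*

*Proof.* By [SV], the trivial module is a summand of $k[G/D]$. Since $G/D$ is affine, restriction preserves injectives. It therefore defines a sum-preserving tensor functor $\mathcal T(G)\to\mathcal T(D)$. This functor is faithful, because its composite with induction is $k[G/D]\otimes-$.

By [Sa, Theorem 1.2], such a functor induces a spectral quotient map on Balmer spectra. This is a topological quotient map when its source is noetherian. Theorem A now shows that $\mathfrak f_1=Y(D)\to\mathfrak X(G)$ is a quotient map. As in Lemma 2.2, whether a closed subset is a union of fibres can be tested on closed points. ∎

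For $GL(m|n)$, write $\mathfrak f_1=\{(b_i,c_i)_{i=1}^d\}$, with $d=\min(m,n)$. Two such points are conjugate exactly when they differ by permutations of the pairs and rescalings $(b_i,c_i)\mapsto(t_ib_i,t_i^{-1}c_i)$. Corollary 7.3 thus recovers the theorem of [BKN].

**Example 7.4: $Q(2)$.** Here $\mathfrak g_1$ consists of the $2\times2$ matrices, and $x^2$ is the matrix square. By Cayley–Hamilton,
$$Y=\{\text{diagonal matrices}\}\cup\{\text{traceless matrices}\}.$$
Let $e\ne0$ be nilpotent, and let $x=\operatorname{diag}(\lambda,\mu)$ with $\lambda\ne\mu$. Then $e$ always lies in the Zariski closure of $\hat Gx$.

If $\lambda+\mu\ne0$, however, the two lines through $x$ and $\operatorname{diag}(\mu,\lambda)$ form a closed saturated set. So some finite-dimensional module has $DS_xM\ne0$ and $DS_eM=0$. If $\lambda+\mu=0$, no such module exists, because the class of $x$ is dense in the traceless matrices. The spectrum is therefore not obtained from the Zariski topology on the set of all odd elements with semisimple square.

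**Example 7.5: all finite-dimensional $\mathfrak{sl}(m|n)$-modules.** Let $k=\mathbb C$ and $m\ne n$. Write an odd element as a pair of rectangular matrices $(B,C)$. Then
$$Y(\mathfrak g)=\{(B,C):BC\text{ and }CB\text{ are diagonal},\ \operatorname{tr}BC=0\}.$$
The group $G_{\rm ad}$ is the image of $GL_m\times GL_n$. So $\mathfrak X(\mathfrak g)$ is the closed subspace $\operatorname{tr}BC=0$ of $\mathfrak X(GL(m|n))$.

By Theorem B and Corollary 7.3, the nonzero finite-dimensional modules, up to building one another, correspond to the nonempty closed cones in the quadric
$$b_1c_1+\dots+b_dc_d=0$$
that are stable under $\mathbb G_m^d\rtimes S_d$. This covers every degree of atypicality and includes the generalized weight modules.

For $\mathfrak{sl}(m|1)$ with $m\ge2$, the case completely classified by Su, the quadric is a pair of lines. There are exactly five thick tensor ideals, supported on the empty set, the origin, either line, or both lines.

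## References

[Bal] P. Balmer, *The spectrum of prime ideals in tensor triangulated categories*, J. Reine Angew. Math. 588 (2005).

[BCR] D. Benson, J. Carlson, J. Rickard, *Thick subcategories of the stable module category*, Fund. Math. 153 (1997).

[BIKP] D. Benson, S. Iyengar, H. Krause, J. Pevtsova, *Stratification for module categories of finite group schemes*, J. Amer. Math. Soc. 31 (2018).

[BK] D. Benson, H. Krause, *Complexes of injective kG-modules*, Algebra Number Theory 2 (2008).

[BKN] B. Boe, J. Kujawa, D. Nakano, *Tensor triangular geometry for classical Lie superalgebras*, Adv. Math. 314 (2017); arXiv:1402.3732.

[De] P. Deligne, *Catégories tensorielles*, Mosc. Math. J. 2 (2002).

[DS] M. Duflo, V. Serganova, *On associated variety for Lie superalgebras*, arXiv:math/0509198.

[Ge] J. Germoni, *Indecomposable representations of special linear Lie superalgebras*, J. Algebra 209 (1998).

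[GHSS] M. Gorelik, C. Hoyt, V. Serganova, A. Sherman, *The Duflo–Serganova functor, vingt ans après*, J. Indian Inst. Sci. 102 (2022).

[Ha] M. Hamil, *On localizing subcategories of Lie superalgebra representations*, arXiv:2503.13639.

[HN] M. Hamil, D. Nakano, *The homological spectrum and nilpotence theorems for Lie superalgebra representations*, arXiv:2404.04457.

[Kr] H. Krause, *The stable derived category of a noetherian scheme*, Compos. Math. 141 (2005).

[Ma] A. Masuoka, *The fundamental correspondences in super affine groups and super formal groups*, J. Pure Appl. Algebra 202 (2005).

[N1] A. Neeman, *The chromatic tower for D(R)*, Topology 31 (1992).

[N2] A. Neeman, *The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel*, Ann. Sci. École Norm. Sup. 25 (1992).

[Ro] M. Rosenlicht, *A remark on quotient spaces*, An. Acad. Brasil. Ci. 35 (1963).

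[Sa] B. Sanders, *The tensor triangular geometry of fully faithful functors*, arXiv:2508.02105.

[SS1] V. Serganova, A. Sherman, *Splitting quasireductive supergroups and volumes of supergrassmannians*, arXiv:2206.07693.

[SS2] V. Serganova, A. Sherman, *Localization theorem for homological vector fields*, arXiv:2210.13264.

[SSV] V. Serganova, A. Sherman, D. Vaintrob, *Sylow theorems for supergroups*, arXiv:2404.11077.

[Su] Y. Su, *Classification of finite dimensional modules of singly atypical type over the Lie superalgebras sl(m/n)*, arXiv:math/9906110.

[SV] V. Serganova, D. Vaintrob, *Localization for CS manifolds and volume of homogeneous superspaces*, arXiv:2212.07503.

[SZ] A. Schwarz, O. Zaboronsky, *Supersymmetry and localization*, Comm. Math. Phys. 183 (1997).
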